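\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm, amssymb, amsmath, amsfonts, mathrsfs}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\dd}{\mathrm{d}}

\numberwithin{equation}{section}

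\title{On driven lattice gases and the Gibbs property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the driven Ising lattice gas of Katz, Lebowitz and Spohn. In every dimension $d \ge 2$, for every non-zero field and every sufficiently small non-zero coupling, we prove that no translation-invariant stationary measure is a Gibbs measure, however slowly the interaction is allowed to decay. The result covers the Metropolis, heat-bath and exponential rates. We show that the Gibbs property would make it cheap to tilt an interface between a full and an empty half-space, whereas an expansion in the coupling shows that the lattice pins this interface. For the Metropolis and heat-bath rates in the plane, we also rule out Markov fields and summable pair interactions at every non-zero coupling.
\end{abstract}

\maketitle

\section{Introduction}

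The driven lattice gas of Katz, Lebowitz and Spohn \cite{kls} is the basic model of an interacting system held out of equilibrium by a constant force. Particles on $\Z^d$ exclude each other, interact through the Ising energy, and jump preferentially along a field. Without the field, the Ising Gibbs measures are stationary. We ask whether, once the field is turned on, the stationary measures are still Gibbs measures for \emph{some} interaction.

Let $d \ge 2$ and $\Omega := \{0,1\}^{\Z^d}$. We identify a configuration $\eta$ with its set of occupied sites, and write $\tau_x \eta := \eta_{x + \cdot}$. A bond $b = (x,x+e_i)$ is \emph{active} if exactly one of its endpoints is occupied. We denote by $\eta^b$ the configuration with the values at the two endpoints exchanged, and set $\nabla_b F(\eta) := F(\eta^b) - F(\eta)$. The formal sums
\[
U(\eta) := -\sum_{x} \sum_{i=1}^d \eta_x \eta_{x+e_i}, \qquad X(\eta) := \sum_x x_1 \eta_x
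\]
have well-defined increments $\nabla_b U$ and $\nabla_b X$. Given a coupling $J \in \R$ and a field $E > 0$, both measured in units of the temperature, the generator is $\mathscr{L} := \sum_b c_b \nabla_b$, with
\begin{equation}
\label{e.rates}
c_b(\eta) := \1_{\{b \text{ active}\}} \, \Phi\big(J \nabla_b U(\eta) - E \nabla_b X(\eta)\big).
\end{equation}
The function $\Phi : \R \to (0,\infty)$ is locally Lipschitz and satisfies the local detailed balance condition
\begin{equation}
\label{e.ldb}
\Phi(-t) = e^t \, \Phi(t).
\end{equation}
The usual choices are the Metropolis rate $\min(1,e^{-t})$, the heat-bath rate $(1+e^t)^{-1}$ and the exponential rate $e^{-t/2}$. A probability measure $\mu$ is stationary if $\mu[\mathscr{L} f] = 0$ for every local $f$. Translation-invariant stationary measures exist at every density, as limit points of stationary measures on tori.

We call a translation-invariant probability measure $\mu$ a \emph{Gibbs measure} if there is a continuous function $h : \Omega \to \R$, not depending on $\eta_0$, such that
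\begin{equation}
\label{e.gibbs}
\mu\big(\eta_0 = 1 \ \big| \ \eta_x, \, x \neq 0\big) = \frac{1}{1+e^{h(\eta)}} \qquad \mu\text{-a.s.}
\end{equation}
This is the quasilocal form of the spatial Markov property. It holds for the Gibbs measures of every absolutely summable interaction; see \cite{efs}.

Whether the driven lattice gas has such a stationary measure is an old question; see \cite{kls,spohn,els} for discussions. The heuristic theory of \cite{zwlv,glms} describes the density fluctuations by a linear equation with a diffusion matrix $\mathsf{D}$ and a noise matrix $\mathsf{Q}$. It predicts correlations of order $|x|^{-d}$ unless these matrices are proportional, even at high temperature. The same dichotomy appears in the work of Gu and Mourrat \cite{gm} on generalized Gaussian free fields. They proceed in two steps. The Markov property forces the energy of the field to be local, which is an exact constraint on the two matrices. An expansion at small ellipticity contrast then shows that the constraint fails for the fields arising in homogenization.

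\medskip

We carry these two steps over to the driven lattice gas, where neither matrix is available. In Section~\ref{s.markov}, we derive from \eqref{e.gibbs} an exact identity for $h$ and test it on two particles. For $d = 2$ and the Metropolis or heat-bath rates, this excludes Markov fields and summable pair interactions for all $J \neq 0$ (Theorem~\ref{t.markov}). In Section~\ref{s.gibbs}, we test the identity on interfaces and expand in $J$. This gives our main result, Theorem~\ref{t.gibbs}: \emph{for each of the three usual rates, every $d \ge 2$, every $E > 0$ and every small enough $J \neq 0$, no translation-invariant stationary measure is a Gibbs measure.}

\medskip

Two comments on the scope of these results are in order. First, neither $J \neq 0$ nor translation invariance can be dropped. For $J = 0$, the Bernoulli measures are stationary. For every $J$, the Gibbs measures of the inhomogeneous energy $JU - EX$ are reversible Markov fields.

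Second, the threshold on $|J|$ in Theorem~\ref{t.gibbs} depends on $E$ and is not explicit. Beyond this threshold we only obtain the weaker conclusion of Theorem~\ref{t.markov}, and the full question remains open there. We do not prove the predicted decay of correlations.

\section{Non-Markov property in the plane}
\label{s.markov}

This section deals with interactions that have some decay. Set $g(t) := e^{t/2} \Phi(t)$, which is an even function by \eqref{e.ldb}.

\begin{thm}
\label{t.markov}
Let $d = 2$, and assume that $g(J-E) \neq g(J+E)$. If a translation-invariant stationary measure satisfies \eqref{e.gibbs}, then
\begin{equation}
\label{e.nonsum}
\sum_{x \neq 0} \big| h(\{x\}) - h(\varnothing) \big| = \infty.
\end{equation}
\end{thm}

For the Metropolis and heat-bath rates, $g(t)$ is strictly decreasing in $|t|$, so the assumption holds for all $J \neq 0$. It fails for the exponential rate. The conclusion excludes Markov fields with positive conditional probabilities, for which $h$ is local. It also excludes every translation-invariant interaction $(I_A)$ with $\sum_{A \ni 0} |A| \, \|I_A\|_\infty < \infty$, since this sum bounds the series in \eqref{e.nonsum} up to a constant.

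\medskip

The rigorous literature on irreversible dynamics has mostly taken the existence of a stationary Gibbs measure as a hypothesis. K\"unsch \cite{kunsch} showed, for spin flips, that all translation-invariant stationary measures are then Gibbs for the same interaction. Asselah \cite{asselah} proved the analogue for exchange dynamics, and Jahnel and K\"oppl \cite{jk} obtained the corresponding variational principle and attractor property for general local updates. Identities like the one in Lemma~\ref{l.balance} below underlie these works, as well as the search for solvable rates in \cite{kls}.

On the negative side, the evidence has come from expansions and from systems of few particles. Long-range correlations were found perturbatively in \cite{zwlv,glms,mr}. Tasaki \cite{tasaki} solved the two-particle problem, and found that a tail of order $|x|^{-d}$ may be present or absent depending on the rates. This is the mechanism behind Theorem~\ref{t.markov}. We add the reduction from infinite volume and a sign argument valid for all parameters. Lefevere and Tasaki \cite{lt} computed the effective interaction to lowest order at high temperature, and a footnote in their preprint sketches an argument based on the non-summability of such terms.

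Information of this kind does not decide whether \eqref{e.gibbs} holds. A continuous function $h$ may satisfy \eqref{e.nonsum}, and it need not depend regularly on $J$. To our knowledge, the failure of \eqref{e.gibbs} had not been proved for the rates \eqref{e.rates} at any value of the parameters.

\subsection{A pointwise identity}

In this subsection $d \ge 2$ is arbitrary, and $\mu$ is a translation-invariant measure satisfying \eqref{e.gibbs}. Let $h_x := h \circ \tau_x$. If $b$ has endpoints $x \in \eta$ and $y \notin \eta$, we set
\begin{equation}
\label{e.gradH}
\nabla_b H(\eta) := h_y(\eta \setminus \{x\}) - h_x(\eta \setminus \{x\}),
\end{equation}
and we set $\nabla_b H := 0$ if $b$ is not active. The next lemma, which is standard, explains the notation.

\begin{lem}
\label{l.energy}
Every cylinder set has positive measure. There is a translation-invariant function $H$ on finite subsets of $\Z^d$ such that $H(\varnothing) = 0$ and $H(A \cup \{x\}) - H(A) = h_x(A)$ for $x \notin A$. Moreover, for bounded measurable $f$,
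\begin{equation}
\label{e.change}
\mu[f(\eta^b)] = \mu\big[f \, e^{-\nabla_b H}\big].
\end{equation}
\end{lem}

\begin{proof}
The first claim holds because $h$ is bounded. By \eqref{e.gibbs},
\[
\mu\big[f \, \1_{\{x \in \eta\}}\big] = \mu\big[f(\eta \cup \{x\}) \, e^{-h_x} \, \1_{\{x \notin \eta\}}\big].
\]
Using this at both endpoints of $b$ gives \eqref{e.change}. Using it to add two particles in either order gives
\[
h_x(\eta) + h_y(\eta \cup \{x\}) = h_y(\eta) + h_x(\eta \cup \{y\})
\]
for almost every $\eta$ with $x,y \notin \eta$. By continuity and full support, this holds for every such $\eta$. Hence $H$ can be defined by adding particles in any order.
\end{proof}

Define
\begin{equation}
\label{e.w}
w_b(\eta) := c_b(\eta^b) \, e^{-\nabla_b H(\eta)} - c_b(\eta).
\end{equation}
These functions are translates of $d$ continuous functions, and $w_b$ vanishes unless $b$ is active.

\begin{lem}
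\label{l.balance}
Assume that $\mu$ is stationary. If $\xi \in \Omega$ is periodic in all $d$ directions, then the sum of $w_b(\xi)$ over the bonds of one period is zero. If $A \subset \Z^d$ is finite, then $\sum_b w_b(A) = 0$.
\end{lem}

\begin{proof}
Let $f$ be the indicator of the event that $\eta = \xi$ on a cube $\Lambda$. By \eqref{e.change},
\[
0 = \mu[\mathscr{L} f] = \sum_{b \cap \Lambda \neq \varnothing} \mu[w_b f].
\]
The ratio $\mu[w_b f]/\mu[f]$ is bounded. By uniform continuity, it differs from $w_b(\xi)$ by a quantity that tends to zero with the inverse of the distance from $b$ to $\Lambda^c$. Dividing by $|\Lambda| \, \mu[f]$ and letting $\Lambda$ grow gives the first claim.

For the second, repeat $A$ with period $n$ in each direction. The active bonds of one period are those of $A$, so we may let $n \to \infty$ by continuity.
\end{proof}

\subsection{Proof of Theorem~\ref{t.markov}}

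Suppose that the series in \eqref{e.nonsum} converges. We obtain a contradiction in three steps.

\medskip

\noindent \emph{Step 1.} We write the equation for two particles. Let $S := \{\pm e_1, \pm e_2\}$ and
\[
r_1(t) := \Phi(t-E) + \Phi(t+E), \qquad r_2(t) := 2\Phi(t).
\]
The relative position of two particles jumps from $x \neq 0$ to $y = x \pm e_i \neq 0$ at rate $r(x,y) := r_i(J\1_S(x) - J\1_S(y))$. Let $P(x) := \exp(h(\varnothing) - h(\{x\}))$, so that $e^{-H(\{z,z+x\})} = e^{-2h(\varnothing)} P(x)$. Lemma~\ref{l.balance} with $A = \{0,x\}$ says that
\[
F(x,y) := P(x) r(x,y) - P(y) r(y,x),
\]
extended by zero on the four bonds at the origin, is a divergence-free flow on $\Z^2$. The rates $r$ are invariant under both coordinate reflections. After averaging over them, we may thus assume that $P$ is a positive reflection-invariant solution with $P - 1$ summable.

Set $u := P e^{-J \1_S} - 1$, which is summable and larger than $-1$. No two points of $S$ are neighbors. Hence, for each bond not containing the origin,
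\begin{equation}
\label{e.ohm}
R(x,y) \, F(x,y) = u(x) - u(y) + B(x,y).
\end{equation}
Here $R = 1/r_i(-J)$ for bonds in direction $i$ that meet $S$, and $R = 1/r_i(0)$ for the others. The term $B$ is antisymmetric, is given by
\[
B(x,y) = \gamma \, (1+u(x)) \quad \text{if } x \in S, \ y = x \pm e_1, \qquad \gamma := \frac{e^J r_1(J)}{r_1(-J)} - 1,
\]
and vanishes on all other bonds. There is no such term in direction $2$ because $e^J r_2(J) = r_2(-J)$. Finally $\gamma \neq 0$, since
\[
e^J r_1(J) - r_1(-J) = 2 e^{J/2} \sinh(E/2) \big(g(J-E) - g(J+E)\big).
\]

\medskip

\noindent \emph{Step 2.} We show that the stream function of $F$ has a sign. Label the face $[i,i+1] \times [j,j+1]$ by $(i,j)$. There is a function $\Psi$ on faces such that $F(x,y)$ equals $\Psi$ on the left of the oriented bond minus $\Psi$ on its right. It takes the same value on the four faces around the origin, and we normalize this value to zero. Then $\Psi$ is odd under both reflections. Since $F$ is summable and the exterior of a square is connected, $\Psi$ has a limit at infinity, which is zero by oddness.

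Let $\mathcal{F}$ be the connected set of faces $(i,j) \neq (0,0)$ with $i,j \ge 0$. Summing \eqref{e.ohm} counterclockwise around $f \in \mathcal{F}$ gives
\begin{equation}
\label{e.curl}
\frac 1 \gamma \sum_{f' \sim f} R_{ff'} \big(\Psi(f) - \Psi(f')\big) =
\begin{cases}
1 + u(e_1) & \text{if } f = (1,0), \\
1 + u(e_2) & \text{if } f = (0,1), \\
0 & \text{otherwise},
\end{cases}
\end{equation}
where $R_{ff'}$ is the value of $R$ on the common side.

Suppose that $\Psi/\gamma \le 0$ somewhere on $\mathcal{F}$. Since $\Psi$ vanishes at infinity, $\Psi/\gamma$ attains its minimum $m \le 0$ over $\mathcal{F}$ at some face $f$. A neighbor of $f$ outside $\mathcal{F}$ carries the value $0$ or $-m$, so all neighbors carry a value at least $m$. By \eqref{e.curl}, they all carry the value $m$, and the right side vanishes at $f$. By connectedness, the same is then true at $f = (1,0)$, which is absurd. Therefore $\Psi/\gamma > 0$ on $\mathcal{F}$.

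\medskip

\noindent \emph{Step 3.} For $j \ge 2$ and $i \in \Z$, equation \eqref{e.ohm} reads
\begin{align*}
\Psi(i,j) - \Psi(i,j-1) & = r_1(0) \big(u(i,j) - u(i+1,j)\big), \\
\Psi(i-1,j) - \Psi(i,j) & = r_2(0) \big(u(i,j) - u(i,j+1)\big).
\end{align*}
Summing the second relation over $i$ shows that $\sum_i u(i,j)$ does not depend on $j \ge 2$. Since $u$ is summable, this quantity is zero. Summing the first relation over $j \ge 2$ and then over $i \ge k$ gives
\[
r_1(0) \sum_{j \ge 2} u(k,j) = - \sum_{i \ge k} \Psi(i,1).
\]
By Step 2, the left side is non-zero and has the sign of $-\gamma$ for every $k \ge 0$, and thus for every $k \in \Z$ by symmetry. Its sum over $k$ cannot vanish, and we have reached a contradiction. \qed

\section{Non-Gibbs property and expansion of the interface energy}
\label{s.gibbs}

We return to general $d \ge 2$ and make no assumption on $h$ beyond continuity. Let
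\[
v(t) := \Phi(-t) - \Phi(t)
\]
be the velocity of an isolated particle in the field $t$. For $t > 0$, the three usual rates give $v(t) = 1 - e^{-t}$, $\tanh(t/2)$ and $2\sinh(t/2)$ respectively. They all satisfy the hypothesis of the next theorem at every $E > 0$.

\begin{thm}
\label{t.gibbs}
Let $d \ge 2$ and $E > 0$. Assume that $v$ is differentiable at $E$ and that $v'(E) \neq 0$. There exists $J_0 = J_0(d,E,\Phi) > 0$ such that if $0 < |J| < J_0$, then no translation-invariant stationary measure is a Gibbs measure.
\end{thm}

The modulus of continuity of $h$ is unknown, so we need a consequence of Lemma~\ref{l.balance} that does not involve it. Interfaces provide one, because $w_b$ vanishes identically in the full and in the empty configuration.

\medskip

For an even integer $L \ge 4$, let $\T := (\Z/L\Z)^{d-1}$ and $\cC := \Z \times \T$. Bonds in direction $e_1$ are called longitudinal, and the others transverse. Let $\cX$ be the countable set of configurations on $\cC$ that differ from $\eta^* := \1_{\{x_1 \le 0\}}$ at finitely many sites. Functions on $\Omega$ are evaluated at $\eta \in \cX$ through the periodic lift of $\eta$. We write $N(\eta)$ for the number of active bonds in $\cC$.

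A \emph{state} is a function $\psi : \cX \to [0,\infty)$ such that $\psi^2$ is a probability measure under which $N$ is integrable. We write $\P_\psi$ and $\E_\psi$ for this measure and its expectation. A \emph{pair} consists of a bond $b$ of $\cC$ and an unordered set $\{\eta,\eta^b\} \subset \cX$ in which $b$ is active. For a pair, we abbreviate
\[
a := \psi(\eta), \qquad a' := \psi(\eta^b), \qquad c := c_b(\eta), \qquad c' := c_b(\eta^b).
\]
The \emph{interface energy} and the mean number of active bonds, per unit area, are
\[
\cE(\psi) := \frac{1}{|\T|} \sum_{\text{pairs}} \big(\sqrt{c} \, a - \sqrt{c'} \, a'\big)^2,
\qquad
\cN(\psi) := \frac{\E_\psi[N]}{|\T|} = \frac{1}{|\T|} \sum_{\text{pairs}} (a^2 + a'^2).
\]
We define $\cD(\psi)$ like $\cE(\psi)$, but with $J = 0$ and with $E$ replaced by $-E$. We also set
\[
V(\eta) := (\eta_0 - \eta_{e_1}) \Big( \sum_{y \sim 0, \, y \neq e_1} \eta_y - \sum_{y \sim e_1, \, y \neq 0} \eta_y \Big),
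\qquad
\cV(\psi) := \frac{1}{|\T|} \sum_{x \in \cC} \E_\psi[V \circ \tau_x].
\]
In the rest of the paper, $C$ denotes a constant depending only on $d$, $E$ and $\Phi$. Note that $|\cV| \le C \cN$.

\begin{lem}
\label{l.expansion}
There is a function $\omega(J) \ge 0$, depending only on $d$, $E$ and $\Phi$, with $\omega(J) = o(|J|)$ as $J \to 0$, such that for $|J| \le 1$, every $L$ and every state,
\begin{equation}
\label{e.expansion}
\tfrac 1 2 \cD - \omega(J) \, \cN \ \le \ \cE - v(E) + J v'(E) \, \cV \ \le \ 2 \cD + \omega(J) \, \cN.
\end{equation}
Moreover,
\begin{equation}
\label{e.coercive}
\cN \le C (1 + \cD).
\end{equation}
\end{lem}

We explain informally how this expansion conflicts with the Gibbs property, and then give the proofs.

\subsection{A formal picture}
\label{ss.formal}

For $s \in \R$, let $\nu_s$ be the product measure, on $\Z^d$ or on $\cC$, under which a site with $x_1 = k$ is occupied with probability
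\[
\rho_k(s) := \frac{1}{1+e^{E(k-s)}}.
\]
These are the blocking measures of the exclusion process with reversed field \cite{liggett}. They describe an interface at height $s$. On $\cC$, the function $\sqrt{\nu_s}$ is a state, and
\begin{equation}
\label{e.blocking}
\cD(\sqrt{\nu_s}) = 0, \qquad \cN(\sqrt{\nu_s}) \le C, \qquad \cV(\sqrt{\nu_s}) = \Theta(s),
\end{equation}
where, writing $\rho_k$ for $\rho_k(s)$,
\begin{equation}
\label{e.Theta}
\Theta(s) := \sum_{k \in \Z} (\rho_k - \rho_{k+1}) \big[ \rho_{k-1} - \rho_{k+2} + 2(d-1)(\rho_k - \rho_{k+1}) \big].
\end{equation}
The function $\Theta$ is continuous and $1$-periodic. We check in Appendix~\ref{ap.theta} that it is not constant.

The rest of this subsection is heuristic. By \eqref{e.expansion}, an interface with slowly varying height $s$ should have energy density close to
\[
v(E) + \mathsf{k}(s) |\nabla s|^2 - J v'(E) \, \Theta(s),
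\]
for some stiffness $\mathsf{k} > 0$. For $J \neq 0$, it therefore prefers certain heights. An interface with small slope $\eps$ must climb from one preferred height to the next through steps, each of which costs about $\sqrt{|J|}$. Its excess energy is thus of order $\eps \sqrt{|J|}$. On the other hand, a stationary Gibbs measure yields an exact ground state of $\cE$, and multiplying this ground state by a slowly varying fugacity tilts it at a cost of order $\eps^2$. The two estimates are incompatible when $\eps \ll \sqrt{|J|}$.

Several ingredients of the proof are borrowed. At $J = 0$, the form $\cE$ is the energy of a ferromagnetic XXZ model, whose interface ground states are well studied \cite{asw,cm}. Producing low-lying states by a slow twist goes back to Lieb, Schultz and Mattis \cite{lsm}, and was used for XXZ interfaces in \cite{bcns}. The bound on the cost of a step follows Modica and Mortola \cite{mm}, and we implement it with block estimates in the style of Guo, Papanicolaou and Varadhan \cite{gpv}.

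\subsection{Proof of the expansion}

\begin{proof}[Proof of Lemma~\ref{l.expansion}]
Consider a pair with longitudinal bond $b = (x,x+e_1)$, labeled so that $\eta_x = 1$, and let $\Delta := \nabla_b U(\eta)$. Then $c = \Phi(J\Delta - E)$ and $c' = \Phi(E - J\Delta)$, and
\begin{equation}
\label{e.flip}
\big(\sqrt{c} \, a - \sqrt{c'} \, a'\big)^2 = v(E - J\Delta) \, (a^2 - a'^2) + \big(\sqrt{c'} \, a - \sqrt{c} \, a'\big)^2.
\end{equation}
Since $\Delta$ is bounded, $v(E - J\Delta) = v(E) - J v'(E) \Delta + o(|J|)$. Summing over the pairs with bond $b$, we have
\[
\sum (a^2 - a'^2) = \E_\psi[\eta_x - \eta_{x+e_1}], \qquad \sum \Delta \, (a^2 - a'^2) = \E_\psi[V \circ \tau_x].
\]
For every $\eta \in \cX$, telescoping along each column gives
\begin{equation}
\label{e.charge}
\sum_{x \in \cC} (\eta_x - \eta_{x+e_1}) = |\T|.
\end{equation}
Hence the first term on the right of \eqref{e.flip} contributes $v(E) - J v'(E) \cV + o(|J|) \cN$ to $\cE$.

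The last term of \eqref{e.flip}, and each transverse term of $\cE$, has the form $(\alpha + \beta)^2$, where $\alpha^2$ is the corresponding term of $\cD$ and $|\beta| \le C|J|(a+a')$. This uses that $\sqrt{\Phi}$ is locally Lipschitz. Now \eqref{e.expansion} follows from
\[
\tfrac 1 2 \alpha^2 - \beta^2 \le (\alpha + \beta)^2 \le 2\alpha^2 + 2\beta^2.
\]

We turn to \eqref{e.coercive}. With $p := \Phi(-E) > q := \Phi(E)$, we have
\[
(\sqrt{q} \, a - \sqrt{p} \, a')^2 + \tfrac 1 2 (p-q)(a^2 - a'^2) \ge \tfrac 1 2 (\sqrt{p} - \sqrt{q})^2 (a^2 + a'^2).
\]
Summing over longitudinal pairs and using \eqref{e.charge}, we bound the mean number of active longitudinal bonds by $C(1+\cD)|\T|$. For a pair with transverse bond $b = (x,x+e_j)$, the bond $b' := (x,x+e_1)$ is active in exactly one of $\eta$ and $\eta^b$, say in $\eta$. Since $a^2 + a'^2 \le 3a^2 + 2(a-a')^2$, we get
\[
\P_\psi(b \text{ active}) \le 3 \, \P_\psi(b' \text{ active}) + 2 \sum_{\text{pairs with bond } b} (a-a')^2.
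\]
The transverse terms of $\cD$ are $\Phi(0)(a-a')^2$, so summing over $b$ gives \eqref{e.coercive}.
\end{proof}

\subsection{Tilting the interface}

The next proposition contains everything that we use about the Gibbs property. It does not require $J$ to be small. For $\eps > 0$ and $x \in \cC$, let
\[
\varphi(x) := \eps \, \mathrm{dist}(x_2, L\Z).
\]

\begin{prop}
\label{p.tilt}
Let $|J| \le 1$, and assume that there is a translation-invariant stationary Gibbs measure. There exist $\kappa \in \R$ and $C_h < \infty$, depending on this measure, such that the following holds for every $\eps \in (0,1]$ and every sufficiently large even~$L$.

\noindent (1) Every state satisfies $\cE(\psi) \ge \kappa - \eps^2 \cN(\psi)$.

\noindent (2) There is a state satisfying $\cE(\psi) \le \kappa + C \eps^2 \cN(\psi)$ and, for all $x \in \cC$,
\begin{equation}
\label{e.follow}
\P_\psi(\eta_x = 1) \le C_h \, e^{-E(x_1 - \varphi(x))}, \qquad \P_\psi(\eta_x = 0) \le C_h \, e^{E(x_1 - \varphi(x))}.
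\end{equation}
\end{prop}

The constant $C$ in (2) does not depend on $h$; this is essential below.

\begin{proof}
\emph{Step 1.} Let $\kappa := w_{(0,e_1)}(\1_{\{x_1 \ge 1\}})$. We show that
\begin{equation}
\label{e.eigen}
\sum_{b \subset \cC} w_b(\eta) = -\kappa \, |\T| \qquad \text{for every } \eta \in \cX.
\end{equation}
Let $\xi_n$ agree with $\eta$ on $\{-n < x_1 \le n\}$ and be $2n$-periodic in $x_1$. For large $n$, the active bonds in one period of $\xi_n$ are those of $\eta$, together with the $|\T|$ bonds $(x,x+e_1)$ with $x_1 = n$. Seen from the latter, $\xi_n$ converges to $\1_{\{x_1 \ge 1\}}$. We apply Lemma~\ref{l.balance} to $\xi_n$ and let $n \to \infty$ to obtain \eqref{e.eigen}.

\medskip

\noindent \emph{Step 2.} We approximate $H$ by an energy of finite range. Let $Q$ range over the cubes with $\ell^d$ sites, and set
\[
h^\ell(\eta) := \ell^{-d} \sum_{Q \ni 0} h(\eta \cap Q).
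\]
Then $\|h^\ell\|_\infty \le \|h\|_\infty$. Moreover $h^\ell \to h$ uniformly as $\ell \to \infty$, because $h$ is uniformly continuous and most of these cubes contain a large neighborhood of the origin. For $L > 2\ell + 2$ and $\eta \in \cX$, define the finite sum
\[
H^\ell(\eta) := \ell^{-d} \sum_{Q \subset \cC} \big( H(\eta \cap Q) - H(\eta^* \cap Q) \big),
\]
where each $Q$ is identified with a cube of $\Z^d$. By Lemma~\ref{l.energy}, adding a particle at $x$ increases $H^\ell$ by $h^\ell(\tau_x \eta)$. Comparing with \eqref{e.gradH}, we get
\[
|\nabla_b H^\ell - \nabla_b H| \le 2 \|h^\ell - h\|_\infty.
\]
Define $w_b^\ell$ by \eqref{e.w} with $H^\ell$ in place of $H$, and fix $\ell$ so large that $|w_b^\ell - w_b| \le \eps^2$. Both functions vanish on inactive bonds, so \eqref{e.eigen} gives
\begin{equation}
\label{e.almost}
\Big| \sum_{b \subset \cC} w_b^\ell + \kappa \, |\T| \Big| \le \eps^2 N \qquad \text{on } \cX.
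\end{equation}

\medskip

\noindent \emph{Step 3.} We prove (1). Define $U$ and $X$ on $\cX$ by subtracting, term by term, their values at $\eta^*$, and set
\[
\psi_0 := \exp\big( -H^\ell + \tfrac 1 2 (JU - EX) \big).
\]
For a pair, let $t := \psi_0(\eta^b)/\psi_0(\eta)$. By \eqref{e.ldb}, we have $\sqrt{c} \, t = \sqrt{c'} \, e^{-\nabla_b H^\ell(\eta)}$. Therefore
\[
c - t \sqrt{cc'} = -w_b^\ell(\eta), \qquad c' - t^{-1} \sqrt{cc'} = -w_b^\ell(\eta^b).
\]
Expanding the squares, we find that every state satisfies
\begin{equation}
\label{e.ground}
|\T| \, \cE(\psi) = - \E_\psi\Big[\sum_{b \subset \cC} w_b^\ell\Big] + \sum_{\text{pairs}} \sqrt{cc'} \, \big(a \, t^{1/2} - a' \, t^{-1/2}\big)^2.
\end{equation}
All sums converge absolutely, since $w_b^\ell$ and $t^{\pm 1}$ are bounded and $\E_\psi[N] < \infty$. Together with \eqref{e.almost}, this proves (1).

\medskip

\noindent \emph{Step 4.} We prove (2), taking $\psi$ proportional to
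\[
\psi_0(\eta) \, \exp\Big( \frac E 2 \sum_{x \in \cC} \varphi(x) (\eta_x - \eta^*_x) \Big).
\]
Adding a particle at $x$ multiplies $\psi^2$ by $e^{-E(x_1 - \varphi(x))}$ times a factor in $[C_h^{-1},C_h]$, where $C_h := \exp(2\|h\|_\infty + 2d)$. In particular,
\[
\psi(\eta)^2 \le \psi(\eta^*)^2 \prod_{x \, : \, \eta_x \neq \eta_x^*} C_h \, e^{EL} \, e^{-E|x_1|}.
\]
Since $\sum_{x \in \cC} e^{-E|x_1|} < \infty$, the function $\psi$ can be normalized and $N$ is integrable. The same observation, applied at the single site $x$, gives \eqref{e.follow}.

For each pair, $a'/a = t e^{\theta}$ with $|\theta| \le E\eps/2$. Hence
\[
\big(a \, t^{1/2} - a' \, t^{-1/2}\big)^2 = 4 a a' \sinh^2(\theta/2) \le C \eps^2 (a^2 + a'^2).
\]
As $\sqrt{cc'} \le C$, the bound on $\cE(\psi)$ follows from \eqref{e.ground} and \eqref{e.almost}.
\end{proof}

\subsection{Proof of Theorem~\ref{t.gibbs}}

Suppose that there is a translation-invariant stationary Gibbs measure for each term of a sequence $J_m \to 0$ with $0 < |J_m| \le 1$. We may assume that the $J_m$ have the same sign, and write $-J_m v'(E) = \sigma |J_m|$ with $\sigma \neq 0$. Let $\theta_* := \min \sigma\Theta$. By Lemma~\ref{l.theta}, there is a compact interval $I$, of length in $(0,1)$, on which $\sigma\Theta > \theta_*$.

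Fix $\delta \in (0,1)$ and set $\eps_m := \delta \sqrt{|J_m|}$. Choose $L_m \ge 2m$ so large that Proposition~\ref{p.tilt} applies with $J_m$ and $\eps_m$, and that
\begin{equation}
\label{e.Lm}
\eps_m L_m \ge 8, \qquad m \, C_h \, e^{-E(\eps_m L_m/8 - m)} \le \tfrac 1 4,
\end{equation}
where $C_h$ is the constant associated with $J_m$. Let $\psi_m$ be the state given by part (2) of the proposition. We pass to subsequences without changing notation. The constants $C$ below do not depend on $\delta$.

\medskip

\noindent \emph{Step 1.} We bound the excess energy of $\psi_m$. Apply part (1) of Proposition~\ref{p.tilt} to $\sqrt{\nu_s}$, where $s$ minimizes $\sigma\Theta$. By \eqref{e.expansion} and \eqref{e.blocking}, the constant $\kappa_m$ associated with $J_m$ satisfies
\[
\kappa_m \le v(E) + |J_m| \, \theta_* + C\big(\eps_m^2 + \omega(J_m)\big).
\]
Combining this with part (2) and the lower bound in \eqref{e.expansion}, we obtain
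\begin{equation}
\label{e.excess}
\tfrac 1 2 \cD(\psi_m) + |J_m| \big(\sigma \cV(\psi_m) - \theta_*\big) \le C \big(\eps_m^2 + \omega(J_m)\big)\big(1 + \cN(\psi_m)\big).
\end{equation}
By $|\cV| \le C\cN$ and \eqref{e.coercive}, this implies $\cD(\psi_m) \le C|J_m|(1+\cD(\psi_m))$. Thus, for large $m$,
\[
\cD(\psi_m) \le C|J_m|, \qquad \cN(\psi_m) \le C.
\]
We may assume that $\cD(\psi_m)/|J_m|$ converges to some $D \ge 0$.

\medskip

\noindent \emph{Step 2.} We identify the local limit of $\psi_m$. Let $\Omega^\circ$ be the locally compact space obtained by removing the two constant configurations from $\Omega$. Define a translation-invariant infinite measure on $\Omega^\circ$ by
\[
\M_m[f] := \frac{1}{|\T|} \sum_{x \in \cC} \E_{\psi_m}[f \circ \tau_x].
\]
A compact subset of $\Omega^\circ$ is covered by finitely many sets of the form $\{b \text{ active}\}$, and each of these has measure at most $\cN(\psi_m) \le C$. We may therefore assume that $\M_m$ converges vaguely to a translation-invariant Radon measure $\M$. In particular $\M_m[f] \to \M[f]$ for every local $f$ that vanishes at both constant configurations.

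Take such an $f$ and a bond $b$. For large $m$, the change of variables $\eta \mapsto \eta^b$ and the Cauchy--Schwarz inequality give
\begin{align*}
\big| \M_m[f(\eta^b)] - \M_m[f e^{-E\nabla_b X}] \big|
& \le \frac{C\|f\|_\infty}{|\T|} \sum_{\text{pairs}} \big| a'^2 - e^{-E \nabla X} a^2 \big| \\
& \le C \|f\|_\infty \sqrt{\cD(\psi_m) \, \cN(\psi_m)},
\end{align*}
where $\nabla X$ is the increment of $X$ across the pair. The right side tends to zero. Hence
\begin{equation}
\label{e.rev}
\M[f(\eta^b)] = \M\big[f \, e^{-E\nabla_b X}\big]
\end{equation}
for all such $f$, and therefore for all measurable $f \ge 0$. By Lemma~\ref{l.definetti},
\[
\M = \int_\R \nu_s \, \alpha(\dd s)
\]
for a locally finite, $1$-periodic measure $\alpha$.

By \eqref{e.charge}, we have $\M_m[\eta_0 - \eta_{e_1}] = 1$. Periodicity of $\alpha$ then gives
\[
1 = \M[\eta_0 - \eta_{e_1}] = \int_{[0,1)} \sum_{k \in \Z} (\rho_k - \rho_{k+1}) \, \dd\alpha = \alpha([0,1)).
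\]
In the same way, $\cV(\psi_m) = \M_m[V]$ converges to $\int_{[0,1)} \Theta \, \dd\alpha$. Dividing \eqref{e.excess} by $|J_m|$ and passing to the limit, we get
\[
\frac D 2 + \int_{[0,1)} (\sigma\Theta - \theta_*) \, \dd\alpha \le C\delta^2.
\]
Both terms are non-negative, so
\begin{equation}
\label{e.upper}
D \le C\delta^2 \qquad \text{and} \qquad \alpha(I) \le C\delta^2.
\end{equation}

\medskip

\noindent \emph{Step 3.} We show that the tilt forces
\begin{equation}
\label{e.lower}
\delta^2 \le C \, D \, \alpha(I).
\end{equation}
The map $s \mapsto \rho_0(s)$ is an increasing homeomorphism from $\R$ onto $(0,1)$. Choose a continuous $\zeta : [0,1] \to [0,1]$, supported in $\rho_0(I)$ and equal to $1$ on some open interval. Choose also a smooth $Z : [0,1] \to [0,1]$ with $Z(0) = 0$ and $Z(1) = 1$, whose derivative has compact support in this open interval. For every large integer $K$,
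\begin{equation}
\label{e.Z}
|r - r'| \le \frac 1 K \quad \implies \quad |Z(r') - Z(r)| \le \frac C K \, \zeta(r).
\end{equation}
Fix such a $K$, let $m \ge K$, and write $\psi$, $L$, $\eps$ for $\psi_m$, $L_m$, $\eps_m$. Define
\[
A_K(\eta) := \frac 1 K \sum_{j=0}^{K-1} \eta_{j e_2}, \qquad G_x := Z(A_K \circ \tau_x), \qquad \Gamma := \frac{1}{|\T|} \sum_{x \in \cC} \big| \E_\psi[G_{x+e_2} - G_x] \big|.
\]

We first bound $\Gamma$ from below. Let $x_1 \in [\eps L/8, 3\eps L/8]$. If $x_2 = 0$, then by \eqref{e.follow} and \eqref{e.Lm}, the $K$ sites defining $G_x$ are all empty with probability at least $3/4$. If $x_2 = L/2$, they are all occupied with probability at least $3/4$. Hence $\E_\psi[G_x]$ varies by at least $1/2$ along each line in direction $e_2$ with this value of $x_1$. There are at least $(\eps L/8) L^{d-2}$ such lines, so
\begin{equation}
\label{e.Gamma.low}
\Gamma \ge \eps/16.
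\end{equation}

For the upper bound, let $T_x$ be the exchange of the values at $x$ and $x + Ke_2$, so that $G_{x+e_2} = G_x \circ T_x$. Since $T_x$ is an involution of $\cX$,
\[
\E_\psi[G_{x+e_2} - G_x] = \frac 1 2 \sum_{\eta \in \cX} (\psi^2 - \psi^2 \circ T_x)(G_x \circ T_x - G_x).
\]
The function $|G_x \circ T_x - G_x|$ is invariant under $T_x$. Writing $\|\cdot\|$ for the norm of $\ell^2(\cX)$ and using \eqref{e.Z}, we deduce that
\begin{align*}
\big| \E_\psi[G_{x+e_2} - G_x] \big|
& \le \|\psi - \psi \circ T_x\| \ \|\psi \, (G_x \circ T_x - G_x)\| \\
& \le \frac C K \, \|\psi - \psi \circ T_x\| \ \E_\psi[\zeta(A_K \circ \tau_x)]^{1/2}.
\end{align*}
The map $T_x$ is a product of exchanges across the $K$ bonds between $x$ and $x + Ke_2$, each used at most twice. Exchanges act isometrically on $\ell^2(\cX)$, so
\[
\sum_{x \in \cC} \|\psi - \psi \circ T_x\|^2 \le 4K^2 \sum_{b \text{ transverse}} \|\nabla_b \psi\|^2 \le C K^2 \, |\T| \, \cD(\psi).
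\]
The Cauchy--Schwarz inequality in $x$ now gives
\[
\Gamma^2 \le C \, \cD(\psi_m) \, \M_m[\zeta(A_K)],
\]
with $C$ independent of $K$. We combine this with \eqref{e.Gamma.low}, divide by $|J_m|$ and let $m \to \infty$. Since $\zeta(A_K)$ is local and vanishes at the constant configurations, we obtain
\[
\delta^2 \le C \, D \int_\R \nu_s[\zeta(A_K)] \, \alpha(\dd s).
\]
As $K \to \infty$, the integrand tends to $\zeta(\rho_0(s)) \le \1_I(s)$ by the law of large numbers. It is bounded by $C \nu_s[A_K(1-A_K)] \le C\rho_0(s)(1-\rho_0(s))$, which is integrable because $\alpha$ is periodic. Dominated convergence yields \eqref{e.lower}.

\medskip

Together, \eqref{e.upper} and \eqref{e.lower} give $\delta^2 \le C\delta^4$ for every $\delta \in (0,1)$. This is false for small $\delta$, and the theorem is proved. \qed

\begin{rem}
We used $\mu$ only through stationarity and the conclusions of Lemma~\ref{l.energy}. These conclusions also hold for mixtures of translation-invariant Gibbs measures whose functions $h$ differ by constants. Both theorems therefore apply to such mixtures over the chemical potential, which are the measures appearing in \cite{asselah}.
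\end{rem}

\appendix

\section{The function $\Theta$ is not constant}
\label{ap.theta}

\begin{lem}
\label{l.theta}
For $d \ge 2$ and $E > 0$, the function $\Theta$ in \eqref{e.Theta} is not constant on $\R$.
\end{lem}

\begin{proof}
Each $\rho_k$ extends to a meromorphic function of $s \in \mathbb{C}$, with simple poles at the points $k + i\pi(2n+1)/E$, $n \in \Z$. On a compact set, $\rho_k - \rho_{k+1} = O(e^{-E|k|})$ as $|k| \to \infty$. The series \eqref{e.Theta} thus defines a meromorphic function on $\mathbb{C}$.

At $s = i\pi/E$, only $\rho_0$ is singular. The product $(\rho_k - \rho_{k+1})(\rho_{k-1} - \rho_{k+2})$ involves four distinct indices, so it is affine in $\rho_0$. The square $(\rho_k - \rho_{k+1})^2$ contains $\rho_0^2$ for $k = 0$ and $k = -1$. Near $i\pi/E$, we therefore have
\[
\Theta = 4(d-1) \rho_0^2 + f_1 \, \rho_0 + f_2
\]
with $f_1$ and $f_2$ holomorphic. Hence $\Theta$ has a double pole, and by the identity theorem it cannot be constant on $\R$.
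\end{proof}

\section{Mixtures of blocking measures}
\label{ap.definetti}

We use de Finetti's theorem for partially exchangeable families; see \cite[Section~3]{aldous}. Consider $\{0,1\}$-valued variables split into countably many infinite classes, under a finite measure that is invariant under finite permutations within each class. Then the frequency of ones along a fixed enumeration of each class exists almost everywhere. Given these frequencies, the variables are independent, and each has the frequency of its class as mean.

\begin{lem}
\label{l.definetti}
Let $d \ge 2$ and $E > 0$. Let $\M$ be a translation-invariant Radon measure on $\Omega^\circ$ that satisfies \eqref{e.rev} for every bond. Then $\M = \int \nu_s \, \alpha(\dd s)$ for a locally finite, $1$-periodic measure $\alpha$ on $\R$.
\end{lem}

\begin{proof}
Each layer $\{x_1 = k\}$ is infinite and connected. By \eqref{e.rev} for transverse bonds, $\M$ is invariant under finite permutations within each layer. Enumerate the layer $\{x_1 = 0\}$, and enumerate the other layers by translation along $e_1$. Let $\varrho_k(\eta)$ be the frequency of occupied sites in layer $k$, when it exists.

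Fix $x \neq y$. The set $B := \{\eta_x = 1, \ \eta_y = 0\}$ is compact in $\Omega^\circ$, so it has finite measure. De Finetti's theorem applies on $B$ to the coordinates other than $x$ and $y$. Let $b = (z,z+e_1)$ be a bond avoiding $x$ and $y$, with $z_1 = k$. We apply \eqref{e.rev} to $f = \1_B \, F(\varrho) \, (1-\eta_z) \eta_{z+e_1}$, where $F \ge 0$ is an arbitrary measurable function of $\varrho = (\varrho_j)_{j \in \Z}$. This shows that, almost everywhere on $B$,
\[
\varrho_k (1 - \varrho_{k+1}) = e^E (1 - \varrho_k) \, \varrho_{k+1} \qquad \text{for all } k \in \Z.
\]
The solutions of this recursion in $[0,1]^\Z$ are $\varrho \equiv 0$, $\varrho \equiv 1$, and $\varrho_k = \rho_k(s)$ with $s \in \R$.

If $\varrho \equiv 0$ on a subset of $B$ of positive measure, then the configuration $\{x\}$ is an atom of $\M$, of finite mass. The configuration $\{x+e_1\}$ has the same mass by translation invariance, and $e^{-E}$ times this mass by \eqref{e.rev}. This is impossible. The case $\varrho \equiv 1$ is excluded in the same way, using the configuration with a single hole at $y$. Countably many sets $B$ cover $\Omega^\circ$. Therefore $\varrho_k(\eta) = \rho_k(s(\eta))$ almost everywhere, for a measurable function $s$ satisfying $s(\tau_{e_1}\eta) = s(\eta) - 1$. Let $\alpha$ be the image of $\M$ under $s$. It is $1$-periodic.

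Let $Y_n$ be the average of $\eta$ over the first $n$ sites of layer $0$. By permutation invariance, $\M[Y_n(1-Y_n)] \le \M[\eta_0(1-\eta_{e_2})] < \infty$. Fatou's lemma gives $\M[\varrho_0(1-\varrho_0)] < \infty$, so $\alpha$ is locally finite. For each $r > 0$, the restriction of $\M$ to $\{|s| \le r\}$ is thus finite, and it is invariant under finite permutations within layers. By de Finetti's theorem, it equals $\int_{[-r,r]} \nu_s \, \alpha(\dd s)$. Letting $r \to \infty$ completes the proof.
\end{proof}

\end{document}
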